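# Nonsmooth optimization from exact function values: faster rates and nearly matching lower bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rando, Molinari, Villa and Rosasco minimize a Lipschitz convex function with $O(d/\varepsilon^2)$ evaluations. We improve this to $O(d^2\log(1+1/(d\varepsilon^2)))$ and prove a lower bound within a factor $\log d$ of it for every $\varepsilon\le c/\sqrt d$. For Goldstein stationarity of nonconvex functions, we improve the best known bound $O(d/(\delta\varepsilon^3))$ when $d\ll\varepsilon^{-2}$. We also show that this bound is optimal up to one logarithm in high dimension when $\varepsilon\le\delta$, answering a question of Xia and Yuan in that regime.

## 1. Introduction

An algorithm is randomized, adaptive and Borel measurable. It receives exact values of $f:\mathbb R^d\to\mathbb R$, and its cost is the number of evaluations. We write $B$ for the Euclidean unit ball and $c,C$ for positive absolute constants. We study two problems.

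* **Convex problem.** The function $f$ is convex and $L$-Lipschitz. Find $\hat x$ with $f(\hat x)-\min_{RB}f\le\varepsilon$.
* **Goldstein problem.** The function $f$ is $L$-Lipschitz and $f(0)-\inf f\le\Delta$. Find a $(\delta,\varepsilon)$-stationary point, meaning $\operatorname{dist}(0,\partial_\delta f(\hat x))\le\varepsilon$. Here $\partial_\delta f(x)$ is the convex hull of the Clarke subdifferentials on $x+\delta B$.

### Previous results

**Convex problem.** The main theorem of [1] gives $O(dL^2R^2/\varepsilon^2)$ evaluations using orthogonal finite differences. Shamir's two-point method [2] has the same cost. Protasov's deterministic method [3] uses $O(d^2\log d\,\log(LR/\varepsilon))$ evaluations; see also [4].

Kerger [5] proved a deterministic lower bound $\Omega(d^2/\log d)$. Zhang, Zhang, Qi and Lin [6] proved the randomized lower bound $\Omega(dk/\log k)$, where $k=\min\{d,L^2R^2/\varepsilon^2\}$. For quadratics, Dorn et al. [7] obtained a bound that saturates at $\Omega(d^2)$. These bounds stop growing as $\varepsilon\to0$. In that limit, the best lower bound I know is the first-order bound $\Omega(d\log(LR/\varepsilon))$ [8, 9].

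**Goldstein problem.** For $L=\Delta=1$, the bound in [1] is $O(d^{3/2}\delta^{-1}\varepsilon^{-4})$. The best known bound is $O(d\Delta L^2/(\delta\varepsilon^3))$, due to Kornowski and Shamir [10].

Xia and Yuan [11] proved the exact-value lower bound $\Omega(d\min\{\Delta/(\delta\varepsilon),L^2/\varepsilon^2\})$ in high dimension. They asked whether the remaining gap calls for better algorithms or stronger lower bounds. Kornowski [12] proved an $\Omega(\Delta L^2/(\delta\varepsilon^3))$ bound for zero-respecting first-order methods when $\Delta\varepsilon\lesssim\delta L^2$.

### New results

**Theorem 1 (convex problem).** Let $0<\varepsilon\le LR$ and
$$U=d^2\log\Big(1+\frac{L^2R^2}{d\varepsilon^2}\Big).$$

(a) There is an algorithm using at most $CU$ evaluations, all in $RB$, whose error is at most $\varepsilon$ both in expectation and with probability at least $0.9$.

(b) If $d\ge C$ and $\varepsilon\le cLR/\sqrt d$, every algorithm with success probability at least $1/2$ needs at least $cU/\log d$ evaluations. This holds with unrestricted queries, and for functions with a global minimizer in $RB$.

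We always have $U\le dL^2R^2/\varepsilon^2$, and the ratio tends to zero as $d\varepsilon^2/(L^2R^2)\to0$. Thus (a) strengthens the complexity bound of [1]. It also saves a factor $\log d$ over [3], using randomization. As $\varepsilon\to0$, part (b) improves the previous lower bound by a factor $d/\log d$. Together with [6], the theorem determines the complexity on the ball within $O(\log d)$, uniformly over $\varepsilon\le cLR$.

**Theorem 2 (Goldstein upper bound).** For $\varepsilon\le L$, the Goldstein problem can be solved with probability at least $0.9$ using
$$C\Big(1+\frac{\Delta}{\delta\varepsilon}\Big)\Big(d+\frac L\varepsilon\Big)\,d\log\Big(1+\frac{L^2}{d\varepsilon^2}\Big)$$
evaluations.

For $\delta\varepsilon\le\Delta$ this is never worse than [10], up to constants. It is polynomially better when $d\le(L/\varepsilon)^{2-c}$.

**Theorem 3 (Goldstein lower bound).** If $\varepsilon\le c\min\{L,\Delta/\delta\}$ and $d\ge(L/\varepsilon)^7$, every algorithm that solves the Goldstein problem with probability at least $1/2$ needs at least
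$$c\,\frac{dL^2}{\varepsilon^2\log(L/\varepsilon)}\,\min\Big\{\frac{\Delta}{\delta\varepsilon},\frac{L^2}{\varepsilon^2}\Big\}$$
evaluations. Queries and outputs are unrestricted.

In these dimensions, this improves [11] by a factor $L^2/(\varepsilon^2\log(L/\varepsilon))$. It matches [10] up to one logarithm whenever $\Delta\varepsilon\le\delta L^2$.

The logarithmic gaps remain open, as does the Goldstein complexity outside this range. The upper bounds concern evaluations only: the algorithms compute exact centroids and use very small difference steps.

### Standard facts

1. **Grünbaum's inequality.** A halfspace whose boundary passes through the centroid of a convex body contains at most $1-1/e$ of its volume.
2. **Šidák's inequality.** The centered Gaussian measure of an intersection of symmetric slabs is at least the product of their measures.
3. **Brascamp–Lieb inequality.** A Gaussian with identity covariance, conditioned on a convex set of positive measure, has covariance at most $I$.
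4. **Carbery–Wright inequality [13].** If $X$ is log-concave and $P\ge0$ is a quadratic polynomial with $\mathbb EP(X)>0$, then $\Pr[P(X)\le t\,\mathbb EP(X)]\le C\sqrt t$.

## 2. Upper bounds

We use the estimator of [1] with $d$ directions, at a random point and a random scale. Randomizing the point follows [4]. Randomizing the scale follows Dorronsoro's quantitative differentiation [14] and removes the need for convexity.

**Lemma 1.** For $r>0$ and $\zeta\in(0,1)$ there is a random pair $(w,h)$, with $\|w\|+\sqrt d\,h<r$, having the following property. For every 1-Lipschitz $f$, point $x$ and orthonormal basis $(e_i)$, the vector
$$\hat g=\sum_{i=1}^d\frac{f(x+w+he_i)-f(x+w-he_i)}{2h}\,e_i$$
satisfies $\Pr[\operatorname{dist}(\hat g,\partial_rf(x))>\zeta]\le\zeta$.

*Proof.* Normalize so that $x=0$, $r=1$ and $f(0)=0$. Multiply $f$ by a $4d$-Lipschitz cutoff that equals 1 on $(1-\frac1{4d})B$ and 0 outside $B$. The product $F$ is $5d$-Lipschitz.

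Take $w$ uniform on $(1-\frac1{2d})B$, which has at least half the volume of $B$. Independently, take $h$ uniform on $\{2^{-j}/(4d^{3/2}):1\le j\le J\}$. On the cube $w+[-h,h]^d$ we have $F=f$. The average $\bar g$ of $\nabla F$ over this cube therefore lies in $\partial_1f(0)$.

As a function of $w$, the difference $\hat g_i-\bar g_i$ is obtained from $F$ by a Fourier multiplier of modulus
$$\left|\frac{\sin h\xi_i}{h}\Big(1-\prod_{l\ne i}\frac{\sin h\xi_l}{h\xi_l}\Big)\right|\le\|\xi\|\min\Big\{\frac2{h\|\xi\|},\,h^2\|\xi\|^2\Big\}.$$
The squares of these bounds sum over dyadic $h$ to at most $C\|\xi\|^2$. Plancherel's theorem gives $\mathbb E\|\hat g-\bar g\|^2\le Cd^3/J$. Take $J\ge Cd^3/\zeta^3$ and apply Markov's inequality. ∎

Call $\hat g$ *good* if $\operatorname{dist}(\hat g,\partial_rf(x))\le\zeta$. Good estimates lie in $2B$. Below, any estimate outside $2B$ is replaced by zero.

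**Lemma 2.** For $0<\gamma\le1$ there are $N\le Cd\log(1+1/(d\gamma^2))$ and a rule choosing $v_t\in B$ from $g_1,\dots,g_{t-1}\in2B$, such that no $u\in B$ satisfies
$$\langle g_t,v_t-u\rangle\ge\gamma\quad\text{for all }t\le N.\tag{1}$$

*Proof.* We bound the number $N$ of rounds for which (1) can hold.

If $d\gamma^2\ge1$, let $v_1=0$ and let $v_{t+1}$ be the projection of $v_t-\gamma g_t/4$ onto $B$. Each round decreases $\|v_t-u\|^2$ by at least $\gamma^2/4$. Hence $N\le4/\gamma^2$, which is of the required order.

Suppose $d\gamma^2<1$, and put $K_0=2B$. Let $c_t$ be the centroid of $K_{t-1}$ and $v_t$ its projection onto $B$. As in the constraint reduction of [15], set $\tilde g_t=g_t+2v_t\mathbf 1[c_t\notin B]$. Define
$$K_t=K_{t-1}\cap\{x:\langle\tilde g_t,x-c_t\rangle\le0\}.$$
If $c_t\notin B$, then $\langle v_t,c_t-u\rangle\ge\|c_t-v_t\|$. So (1) implies $\langle\tilde g_t,c_t-u\rangle\ge\gamma$ for every $t$. Consequently $K_N\supseteq u+S$, where
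$$S=\{s:\ |\langle\tilde g_t,s\rangle|\le\gamma\text{ for all }t,\quad |s_i|\le\gamma/4\text{ for all }i\}.$$
Since $\|\tilde g_t\|\le4$, each of these slabs has probability at least $0.95$ under $\mathcal N(0,\gamma^2I/64)$. Šidák's and Grünbaum's inequalities give
$$(2\pi\gamma^2/64)^{d/2}\,0.95^{N+d}\le\operatorname{vol}K_N\le(1-1/e)^N(8\pi e/d)^{d/2}.$$
Thus $1.5^N\le(C/(d\gamma^2))^{d/2}$, as required. ∎

**Proof of Theorem 1(a).** Normalize $L=R=1$. Use Lemma 2 with $\gamma=\varepsilon/4$, and Lemma 1 with $r=\varepsilon/20$ and $\zeta=\varepsilon/(20N)$. In round $t$, evaluate $f$ at $x_t=(1-r)v_t$, and let $g_t$ be the estimate at $x_t$. Output the best $x_t$. The cost is $(2d+1)N$.

Let $x^*$ minimize $f$ on $B$. By convexity, every $g\in\partial_rf(x_t)$ satisfies
$$f(x_t)-f(x^*)\le\langle g,x_t-x^*\rangle+2r.$$
If $g_t$ is good and $x_t$ has error greater than $\varepsilon/2$, it follows that
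$$\langle g_t,v_t-x^*\rangle\ge\varepsilon/2-3r-2\zeta\ge\gamma.$$
By Lemma 2, the output has error at most $\varepsilon/2$ whenever all estimates are good. The complementary event has probability at most $\varepsilon/20$, and the error is always at most 2. ∎

**Proof of Theorem 2.** We follow the cutting-plane descent scheme of Davis et al. [16], screening each candidate gradient with two evaluations.

Normalize $L=1$, and put $s=\delta/2$, $r=s\varepsilon/16$ and $\gamma=\varepsilon/4$. At the current point $x$, initially 0, run the rule of Lemma 2. When it proposes $v$, test whether
$$f(x+sv)\le f(x)-s\varepsilon/4.$$
If so, move to $x+sv$ and restart the rule. There are at most $8\Delta/(\delta\varepsilon)$ moves.

Otherwise choose a basis with $v=\|v\|e_1$. Draw $t$ uniformly from $[0,s]$, and consider the estimator of Lemma 1 at $x+tv$. The number $Z=\langle\hat g,v\rangle\le1$ costs two evaluations. For fixed $(w,h)$,
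$$Z=\frac{d}{dt}\,\frac1{2h}\int_{-h}^hf(x+tv+w+\sigma e_1)\,d\sigma.$$
Therefore $\mathbb EZ\ge(f(x+sv)-f(x)-2r)/s\ge-3\varepsilon/8$, and so $\Pr[Z\ge-\varepsilon/2]\ge\varepsilon/12$.

Repeat until $Z\ge-\varepsilon/2$. Then compute the rest of $\hat g$ and give it to the rule. This takes $O(d+1/\varepsilon)$ evaluations in expectation, and the accepted estimate is good with probability at least $1-12\zeta/\varepsilon$. Choose $\zeta\le\varepsilon/4$ so small that all accepted estimates are good with probability at least $0.95$.

Output $x$ after $N$ rounds without a move. If $x$ were not stationary, some unit vector $u$ would satisfy $\langle g,u\rangle<-\varepsilon$ for all $g\in\partial_\delta f(x)$. Every good accepted estimate would then satisfy $\langle\hat g,v-u\rangle\ge\varepsilon/2-\zeta\ge\gamma$, contradicting Lemma 2. Truncating the algorithm at 20 times the bound on its expected cost completes the proof. ∎

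## 3. What exact values reveal

A *list* is a function of the form
$$y_1\diamond_1\big(y_2\diamond_2(\cdots\diamond_{k-1}y_k)\big),\qquad \diamond_l\in\{\max,\min\}.$$
Let $k\ge2$, and let $a_1,\dots,a_k$ be independent $\mathcal N(0,I_n)$ vectors. A *list query* specifies $x\in\mathbb R^n$, $b\in\mathbb R^k$ and the operations. It returns the value of the list at $y_l=\langle a_l,x\rangle+b_l$.

We also reveal a *label*, defined as follows. Break ties by index, and let $y_i$ be the entry the list selects. Say that $l\ne i$ *yields* if $l<k$ and $y_l\diamond_ly_i$ selects $y_i$. Let $i'$ be the first index after $i$ that does not yield, with $i'=k$ if $i=k$. The label is $(i,i')$.

For $i<k$, the value of the sublist starting at $i+1$ lies on the same side of $y_i$ as $y_{i'}$. Hence the label equals $(i,i')$ exactly when:

* every $l<i'$ other than $i$ yields; and
* if $i<k$, then $i'$ does not yield and $y_i\diamond_iy_{i'}$ selects $y_i$.

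There are at most $k^2$ labels. Given the value $y_i$, each condition above restricts a single $a_l$ to a convex set.

Product posteriors and posterior means were used for maxima in [6], and product uncertainty sets in [5]. The next lemma handles lists by counting label sequences.

**Lemma 3.** Let $\mathcal H$ be the labelled transcript of a deterministic strategy making $T$ list queries. Write $a=(a_l)_l$ and $\mu=\mathbb E[a\mid\mathcal H]$.

1. Given $\mathcal H$, the $a_l$ are independent. Each is a standard Gaussian on an affine subspace $E_l$, conditioned on a convex set of measure $p_l>0$. Moreover, $\sum_l\operatorname{codim}E_l\le T$ and $\mathbb E\prod_lp_l^{-1}\le k^{2T}$.
2. For every $\mathcal H$-measurable unit vector $w$, we have $\Pr[|\langle a-\mu,w\rangle|>s\mid\mathcal H]\le2e^{-s^2/2}$.
3. $\mathbb E\|\sum_l\mu_l\|^2\le10(T+1)\log k$.

*Proof.* For each label sequence $\sigma$, consider the *forced run*: each query is answered with the prescribed label $(i,i')$ and the value $y_i$, whether or not that label is correct. Extend the strategy arbitrarily to inconsistent transcripts.

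This run makes $T$ adaptive linear measurements, each of one vector. Given its transcript $\mathcal H_\sigma$, the vectors are independent Gaussians on affine subspaces of total codimension at most $T$.

Let $\Omega_\sigma$ be the event that the true labels are $\sigma$. On it, the true and forced runs coincide. By induction over the queries, $\Omega_\sigma$ has the form $\{a_l\in C_l\text{ for all }l\}$, where the convex sets $C_l$ are determined by $\mathcal H_\sigma$. This gives the stated posterior, with $\prod_lp_l=\Pr[\Omega_\sigma\mid\mathcal H_\sigma]$. Each $\sigma$ contributes at most 1 to $\mathbb E\prod_lp_l^{-1}$, proving part 1.

By Brascamp–Lieb, every exponential tilt of the posterior has covariance at most $I$. Its centered log moment generating function is therefore at most $\|\cdot\|^2/2$. This proves part 2.

For part 3, choose a unit vector $w_\sigma$, determined by $\mathcal H_\sigma$, that is parallel to $\mu$ on $\Omega_\sigma$. Conditional Jensen gives
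$$\mathbb E\|\mu\|^2\le\mathbb E\max_\sigma\langle w_\sigma,a\rangle^2.$$
Orthonormalize the measurements of the forced run, followed by $w_\sigma$. The resulting coordinates of $a$ are independent standard Gaussians, so $\langle w_\sigma,a\rangle^2$ is stochastically dominated by $\chi^2_{T+1}$. Since $\mathbb Ee^{\chi_m^2/4}=2^{m/2}$,
$$\mathbb E\|\mu\|^2\le4\log\big(k^{2T}2^{(T+1)/2}\big)\le10(T+1)\log k.$$
Finally, conditional independence gives $\mathbb E\langle\mu_l,\mu_m\rangle=\mathbb E\langle a_l,a_m\rangle=0$ for $l\ne m$. ∎

In both lower bounds we draw the objective at random and fix the algorithm's seed. Averaging over the seed then gives a fixed hard objective.

## 4. Proof of Theorem 1(b)

### One scale

Let $n=\lfloor d/2\rfloor$ be large, ignoring one coordinate if $d$ is odd. Let $A$ be an $n\times n$ standard Gaussian matrix with rows $a_l$, conditioned on $\|A\|\le3\sqrt n$. This event has probability at least $1-e^{-n/2}$.

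Put $u=\frac1n\sum_la_l$, so $\|u\|\le3$. Let $\phi(x)=\max_{\|y\|\le4}(\langle y,x\rangle-\|y\|^2/2)$. For $X=(x,z)\in\mathbb R^{2n}$ define
$$g(X)=\max\left\{\max_l\Big(z_l+\frac{\langle a_l,x\rangle}{\sqrt n}\Big)-\frac1n\sum_lz_l+\frac{\phi(x)}{\sqrt n},\ \ \|X\|-20\right\}.$$
This function is convex and 5-Lipschitz, and $g(0)=0$.

The first branch is at least $(\langle u,x\rangle+\phi(x))/\sqrt n$, with equality when $z=-Ax/\sqrt n$. Also $\phi(x)=\|x\|^2/2$ on $4B$. Thus $X^*=(-u,Au/\sqrt n)$ is a minimizer, with $\|X^*\|\le10$ and value $g^*\le0$, and
$$g(X)-g^*\ge\max\Big\{\frac{\min\{\|x+u\|^2,1\}}{2\sqrt n},\ \|X\|-20\Big\}.\tag2$$

**Lemma 4.** After $T\le n^2/8$ evaluations of $g$, any output has error greater than $cn^{-1/2-32T/n^2}$ with probability at least $0.97$.

*Proof.* First drop the conditioning on $A$. An evaluation of $g$ needs one list query. By Lemma 3 and Markov's inequality, with probability at least $0.99$,
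$$\sum_l\log(1/p_l)\le2T\log n+5.$$
On this event, at least $n/2$ indices satisfy both $m_l:=\dim E_l\ge n/2$ and $\log(1/p_l)\le4(2T\log n+5)/n$.

The posterior density of $a_l$ on $E_l$ is at most $(2\pi)^{-m_l/2}/p_l$. Let $\Sigma_l$ be its covariance. Since Gaussians maximize entropy at a given variance,
$$\frac{m_l}2\log(2\pi)+\log p_l\le\frac{m_l}2\log\frac{2\pi e\operatorname{tr}\Sigma_l}{m_l}.$$
Hence $\operatorname{tr}\Sigma_l\ge(m_l/e)p_l^{2/m_l}$. By conditional independence, on the same event,
$$\mathbb E[\|\hat x+u\|^2\mid\mathcal H]\ge n^{-2}\sum_l\operatorname{tr}\Sigma_l\ge cn^{-32T/n^2}.$$
The posterior is log-concave. By Carbery–Wright, $\|\hat x+u\|^2$ exceeds a constant multiple of this bound with conditional probability at least $0.99$. Restore the conditioning on $A$ and apply (2). ∎

### Nesting the scales

We nest rescaled instances, as in classical first-order lower bounds [8]. Set $T_0=\lfloor n^2/8\rfloor$, $\theta=n^{-5}$ and $\lambda=\theta/1000$. Apply Lemma 4 to the best query. For large $n$, the probability that any of $T_0$ queries has $g\le g^*+2\theta$ is at most $0.03$.

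Let $f_1$ be a copy of $g$. With a fresh independent copy at each step, define
$$f_{m+1}(X)=\max\{g(X),\ g^*+\theta+\lambda^2f_m(Y)\},\qquad Y=(X-X^*)/\lambda.$$
We claim inductively that $f_m$ is convex and 5-Lipschitz, that $f_m(0)\in[0,1]$, and that $f_m$ has a minimizer $Y^*\in11B$. Convexity and the Lipschitz bound are immediate.

The induction hypothesis gives $|\lambda^2f_m(Y)|\le\lambda^2+5\lambda\|X-X^*\|$. For $\|X\|\le30$, the second branch is therefore within $\theta/4$ of $g^*+\theta$. In particular, $f_{m+1}(0)\in[0,1]$. For $\|X\|>30$, that branch is at most $g^*+\|X\|-20\le g(X)$. Thus
$$g(X)>g^*+2\theta\quad\Longrightarrow\quad f_{m+1}(X)=g(X).\tag3$$

At $X^*+\lambda Y^*\in11B$, the second branch attains its minimum and exceeds the first, which is at most $g^*+55\lambda$. So this point minimizes $f_{m+1}$. This completes the induction and gives
$$\min f_{m+1}\le g^*+\tfrac54\theta,\qquad f_{m+1}(X)-\min f_{m+1}\ge\lambda^2\big(f_m(Y)-\min f_m\big).\tag4$$

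Run the algorithm on $f_M$, counting its output as a last query. Number the copies of $g$ from the outside inward. A point *passes* a copy if, in that copy's coordinates, it has $g\le g^*+2\theta$. By (4), a point of error at most $\lambda^{2M}$ passes every copy.

Let $\tau_j$ be the first time a query passes copies $1,\dots,j$, with $\tau_0=1$. Condition on the first $j-1$ copies. By (3), they determine $\tau_{j-1}$ and the queries through that time. From then until copy $j$ is passed, each answer can be simulated with one evaluation of copy $j$. Hence
$$\Pr[\tau_j<\tau_{j-1}+T_0]\le0.03.$$
By Markov's inequality, with probability at least $0.94$ at most $M/2$ indices satisfy $\tau_j<\tau_{j-1}+T_0$. In that case $\tau_M\ge MT_0/2$.

By scaling, take $L=5$ and $R=11$. If $\varepsilon\le\lambda^2$, choose $M=\lfloor\log(1/\varepsilon)/(2\log(1/\lambda))\rfloor$. This gives the lower bound $cn^2\log(1/\varepsilon)/\log n$.

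If $\lambda^2<\varepsilon\le c'/\sqrt n$, with $c'$ small, Lemma 4 gives the lower bound
$$\min\Big\{T_0,\ \frac{n^2}{32\log n}\log\frac c{\varepsilon\sqrt n}\Big\}.$$
Here $\log(1/\varepsilon)=O(\log n)$. Both cases therefore give $\Omega(U/\log d)$. ∎

## 5. Proof of Theorem 3

Let $k$ be large, $1\le M\le k$ and $n=\lfloor d/2\rfloor\ge k^{7/2}$. All $o(1)$ terms refer to $k\to\infty$, uniformly in $n$, $M$ and the point considered.

For $0\le j\le M$, let $A_j$ have $k$ rows $a_{j,l}\sim\mathcal N(0,I_n/n)$, and let $q_j\sim\mathcal N(0,I_n/n)$. All these vectors are independent. Put $u_j=k^{-1/2}\sum_la_{j,l}$.

Let $\mathcal G$ be the event that each of the families $(a_{j,l})$, $(u_j)$ and $(q_j)$ has Gram matrix within $k^{-1.7}$ of the identity, entrywise. Gaussian concentration gives $\Pr[\mathcal G]=1-o(1)$. Geometric estimates below assume $\mathcal G$. Probability estimates use the unconditioned law.

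### 5.1 Concealing a linear function

The key step is to approximate $\langle u_j,x\rangle$ by a function whose exact values reveal $u_j$ about $k/\log k$ times more slowly.

**Lemma 5.** For every $\gamma>0$ there is $\Phi:\mathbb R^k\to\mathbb R$ with $|\Phi(z)-\frac1k\sum_lz_l|\le4k\gamma$ that agrees, on each cube $z^0+[-\gamma,\gamma]^k$, with a list of shifted coordinates $z_l+b_l$.

*Proof.* For $m\ge2$, let $Z_m$ be continuous with $Z_m(0)=0$, and let its slope alternate between 1 on intervals of length $4\gamma$ and 0 on intervals of length $4(m-1)\gamma$. Then $|Z_m(t)-t/m|\le4\gamma$. Define
$$\Phi_k=z_k,\qquad \Phi_l=\Phi_{l+1}+Z_{k-l+1}(z_l-\Phi_{l+1}),\qquad\Phi=\Phi_1.$$
Each step updates a running mean with error at most $4\gamma$, which proves the approximation bound.

Suppose $\Phi_{l+1}$ is a list on the cube. Lists are 1-Lipschitz in $\ell_\infty$, so $z_l-\Phi_{l+1}$ ranges over an interval of length at most $4\gamma$. Its interior contains at most one breakpoint of $Z_{k-l+1}$. Hence $\Phi_l$ is the maximum or minimum of $z_l+b$ and $\Phi_{l+1}+b'$ for suitable constants, and is again a list. ∎

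Fix $\gamma=k^{-1.6}$. Let $\rho(x)=\sqrt{1+\|x\|^2}$, and put $\omega_m=(1-|\log_2\rho-m|)_+$ for integers $m\ge0$. These weights sum to 1. At most two are nonzero, and those satisfy $\rho/2<2^m<2\rho$. Define
$$s_j(x)=\sqrt k\sum_m\omega_m(x)\,2^m\Phi(2^{-m}A_jx),\qquad e_j(x)=s_j(x)-\langle u_j,x\rangle.$$

Almost everywhere, $\nabla\Phi$ is a coordinate vector and $\|\nabla\omega_m\|\le2/\rho$. Since $k^{3/2}\gamma=o(1)$, the gradient $\nabla e_j$ is within $o(1)$ of a convex combination of vectors $\sqrt k\,a_{j,l}-u_j$. Consequently,
$$|e_j|=o(1)\rho,\qquad\|\nabla e_j\|\le C\sqrt k,\qquad\langle\nabla e_j,u_i\rangle=o(1)\quad\text{for all }i.\tag5$$

**Lemma 6.** Fix $\eta\in(0,1)$ and put $T_1=\lfloor\eta^2nk/(2400\log k)\rfloor$. For large $k$, with probability at least $0.9$, all of $T_1$ adaptive queries to $s_j$ satisfy $|\langle u_j,x\rangle|\le\eta\rho(x)$.

*Proof.* Simulate each query using at most two list queries. For each relevant $m$, use the list that agrees with $\Phi$ on the cube centered at the current posterior mean of $2^{-m}A_jx$.

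Since $\|2^{-m}x\|\le2$, Lemma 3(2) shows that the true vector misses this cube with probability at most $2ke^{-n\gamma^2/8}$. As $n\gamma^2\ge n^{3/35}$, the entire simulation is correct with probability $1-o(1)$.

In the simulation, the posterior means $m_t$ of $u_j$ form a martingale. Lemma 3(3) and Doob's inequality give
$$\Pr\Big[\max_t\|m_t\|>\eta/2\Big]\le\frac4{\eta^2}\cdot\frac{10(2T_1+1)\log k}{nk}\le0.05.$$
At each query, Lemma 3(2) bounds the probability of $|\langle u_j-m_t,x\rangle|>\eta\|x\|/2$ by $2e^{-n\eta^2/8}$. A union bound finishes the proof. ∎

### 5.2 The stage functions

The large gradients of $e_j$ could cancel other gradients and create stationary points. By (5), they barely affect derivatives along the $u_i$. We therefore use $e_j$ only where some $u_i$ is a descent direction.

Put $\theta_i(x)=\langle u_i,x\rangle/\rho(x)$. Since $\sum_i\theta_i^2\le1+o(1)$, at most one $|\theta_i|$ exceeds $0.75$. Fix smooth nondecreasing functions $\alpha,\chi:\mathbb R\to[0,1]$ such that:

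* $\alpha=0$ below $0.8$, $\alpha=1$ above $0.83$, and $\alpha'\ge20$ on $[0.81,0.82]$;
* $\chi=0$ below $0.81$ and $\chi=1$ above $0.82$.

We choose absolute constants in the following order: $\lambda$ large, $R_1$ large, $\eta$ small, $\kappa\le1/4$ small, and $\delta_0$ small.

Let $\nu$ and $\beta$ be smooth $[0,1]$-valued cutoffs. Take $\nu=1$ on $[-\eta,\eta]$ and $\nu=0$ outside $[-2\eta,2\eta]$. Take $\beta=0$ below $R_1$ and $\beta=1$ above $2R_1$. Set $\beta_{ij}=1$ for $i\ge j$, and $\beta_{ij}=\beta(\rho)$ for $i<j$. For $1\le j\le M$ define
$$h=3-\sum_{i=1}^M\big[\alpha(\theta_{i-1})+\chi(\theta_{i-1})\theta_i\big],\qquad H=\rho h,\qquad \bar G_j=H-\lambda\theta_{j-1},$$
$$G_j=\bar G_j-\sum_{i=1}^M\chi(\theta_{i-1})\,\nu(\theta_i)\,\beta_{ij}\,e_i.$$

Locally, at most one term in each sum is nonzero, and $1\le h\le4$. With $\xi=x/\rho$,
$$\nabla\theta_i=\frac{u_i-\theta_i\xi}{\rho},\qquad\nabla H=h\xi+\sum_i\frac{\partial h}{\partial\theta_i}(u_i-\theta_i\xi).\tag6$$
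Thus $\|\nabla H\|\le C$, and $\bar G_j$ has gradient and Hessian bounded by $C\lambda$. The coefficient of $e_i$ has gradient $O(1/\rho)$. By (5), $G_j$ is $C\sqrt k$-Lipschitz, and almost everywhere
$$\partial_{u_i}G_j=\partial_{u_i}\bar G_j+o(1)\quad\text{for all }i.\tag7$$

**Lemma 7.** Let $V$ be a ball of radius $2\delta_0$ on which $|\theta_i|\le3\eta$ for all $i\ge j$. Then some $w$ with $\|w\|\le2$ satisfies $\partial_wG_j\le-1/4$ almost everywhere on $V$.

*Proof.* **Case 1.** Some point of $V$ and some $i\le j$ satisfy $p:=\theta_{i-1}\ge0.81$ and $|\theta_i|\le3\eta$, with either $i=j$ or $\rho\ge R_1$.

At that point, (6) gives
$$\partial_{u_{i-1}}H\le3-20(1-0.82^2)+O(\eta)+o(1)\quad\text{if }p\le0.82,$$
$$\partial_{u_i}H=-1+O(\eta)+o(1)\quad\text{if }p>0.82.$$
Let $w$ be the corresponding direction. If $i=j$, the derivative of $-\lambda\theta_{j-1}$ along $w$ is at most $C\lambda\eta+o(1)$. If $\rho\ge R_1$, it is at most $C\lambda/R_1$. Hence $\partial_w\bar G_j\le-1/2$ at this point. The Hessian bound and (7) give the claim on $V$.

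**Case 2.** There is no such point. Then every coefficient of $e_i$ vanishes on $V$, so $G_j=\bar G_j$ there. Also $p:=\theta_{j-1}<0.81$. By the Hessian bound, it suffices to show $\|\nabla\bar G_j\|\ge1/2$ at the center.

* If $\rho\le\sqrt\lambda$ and $p\ge-0.81$, then $\partial_{u_{j-1}}\bar G_j\le C-0.3\sqrt\lambda\le-1$.
* If $\rho>\sqrt\lambda$, then (6) and $\|\xi\|^2=1-\rho^{-2}$ give
$$\langle\nabla\bar G_j,\xi\rangle=h(1-\rho^{-2})+O(\rho^{-2})-\lambda p/\rho^3\ge1/2.$$
* If $p<-0.81$, then $h=3$ locally and $\|\xi\|\ge0.8$. Thus $\langle\nabla\bar G_j,\xi\rangle=3\|\xi\|^2-\lambda p/\rho^3\ge1$. ∎

### 5.3 Linking the stages

A second variable $v\in\mathbb R^n$ selects the stage. Hidden chains of this kind originate in [17]. Separate variables for the chain and the estimation task appear in [11], and a chain of $M$ blocks of size $k$ appears in [12].

Let $\tilde v$ be the projection of $v$ onto $kB$, and put $y_j=\langle q_j,\tilde v\rangle$. Write $[t]_a^b$ for $t$ clipped to $[a,b]$. Define
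$$\sigma_j=[\,|y_j|-2\,]_0^1,\qquad \pi_j=(1-\sigma_j)\prod_{i=1}^{j-1}\sigma_i,\qquad \pi_{M+1}=\prod_{i=1}^M\sigma_i,$$
$$\iota_j(x)=\max_{i\ge j}\big(1-\nu(\theta_i(x))\big),\qquad F_j=G_j(x)-\kappa\,\iota_j(x)[y_j]_{-2}^2,\qquad F_{M+1}=G_M.$$
Let $\psi(t)=\operatorname{sign}(t)[\,|t|-1\,]_0^3$. The hard function is
$$F(x,v)=\sum_{j=1}^{M+1}\pi_jF_j-(3\lambda+1)\sum_{j=1}^M\psi(y_j)+K(\|v\|-k/2)_+.$$

The weights $\pi_j$ sum to 1. The coefficients of $e_i$ in different $G_j$ agree for $\rho\ge2R_1$. Thus (5) gives $|F_j-F_{j'}|\le3\lambda$ and $F_j\ge-3\lambda$.

Let $W(x,y)$ denote the first two terms of $F$. The mixture $\sum_j\pi_jF_j$ is affine in each $\sigma_i$, with slope at most $3\lambda$ in absolute value. Therefore, almost everywhere,
$$|\partial_{y_i}W|\le C,\qquad \partial_{y_i}W\le-1\quad\text{when }1<|y_i|<4.\tag8$$
In particular, $W$ is $C_1\sqrt k$-Lipschitz in $v$ for some constant $C_1\ge1$. Set $K=4C_1\sqrt k$. Then
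$$\operatorname{Lip}(F)\le C\sqrt k,\qquad F(0)-\inf F\le CM.\tag9$$

**Lemma 8.** No point with $|y_M|\le1$ is $(\delta_0,\kappa/5)$-stationary for $F$.

*Proof.* Let $(x_0,v_0)$ be such a point. It suffices to find a direction of norm at most 2 along which the derivative is at most $-\kappa/2$ almost everywhere in the ball of radius $2\delta_0$ around it.

If $\|v_0\|\ge k-1$, the direction $(0,-v_0/\|v_0\|)$ works by the choice of $K$.

Otherwise $\tilde v=v$ on the ball. Wherever $|y_i|\le4$, the Gram bound and (8) give
$$\partial_{(0,q_i)}F=\partial_{y_i}W+O(Mk^{-1.7})+O(K/k)=\partial_{y_i}W+o(1).$$
If some $|y_i(v_0)|$ lies in $[1.5,3.5]$, the direction $(0,q_i)$ therefore works.

In the remaining case, let $j$ be the first index with $|y_j(v_0)|<1.5$. Then $\pi_j=1$ throughout the ball. There are two possibilities.

* Some $i\ge j$ has $|\theta_i(x_0)|>2.5\eta$. Then $\iota_j=1$ on the ball, so $\partial_{y_j}W\le-\kappa$. The direction $(0,q_j)$ works.
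* Otherwise Lemma 7 applies. The term $F_j-G_j$ is $C\kappa/\eta$-Lipschitz in $x$. For small $\kappa$, the direction $(w,0)$ has derivative at most $-1/8$. ∎

### 5.4 Counting evaluations

Call a point *$J$-quiet* if $|\theta_i|\le\eta$ and $|y_i|\le1$ for all $i\ge J$. At such a point:

* $\pi_j=0$ for $j>J$, and $\iota_J=0$;
* for $i\ge J$, we have $\sigma_i=\psi(y_i)=0$ and $\nu(\theta_i)=1$;
* in every $G_j$ with $j\le J$, the terms indexed by $i>J$ vanish, and the terms involving $A_J$ combine to $-\chi(\theta_{J-1})s_J(x)$.

So at $J$-quiet points, $F$ is given by a formula $F^{[J]}$ that uses only $(A_i,q_i)_{i<J}$ and the single value $s_J(x)$.

Suppose the algorithm makes $N<MT_1/2$ queries, counting its output. Consider an ideal run with a counter $J$, initially 1. At each query, increase $J$ as long as $J\le M$ and $|\theta_J|>\eta$. Stop if $J=M+1$, and otherwise answer with $F^{[J]}$.

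This run does not inspect $A_i$ while $J<i$, or $q_i$ while $J\le i$. By Gaussian tails, the probability that some answered query is not $J$-quiet is at most
$$2NM\big(e^{-n\eta^2/2}+e^{-n/(2k^2)}\big)=o(1).$$
Outside this event, the real and ideal runs agree until the ideal run stops. If it never stops, the output has $|y_M|\le1$, so on $\mathcal G$ it is not stationary.

Let $\tau_j$ be the time at which the counter first exceeds $j$, with $\tau_0=1$. Condition on the earlier stages. While $J=j$, the ideal run is an algorithm querying $s_j$, for an independent $A_j$. Lemma 6 gives
$$\Pr[\tau_j<\tau_{j-1}+T_1]\le0.1.$$
Stopping within $N$ queries requires more than $M/2$ of these events, which has probability at most $0.2$. Conditional on $\mathcal G$, the algorithm therefore succeeds with probability at most $0.2+o(1)$. Hence $\Omega(Mnk/\log k)$ evaluations are necessary.

Finally, take
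$$f(X)=\frac{5\delta\varepsilon}{\kappa\delta_0}F\Big(\frac{\delta_0X}{\delta}\Big),\qquad k=\Big\lfloor\frac{c_1L^2}{\varepsilon^2}\Big\rfloor,\qquad M=\min\Big\{k,\Big\lfloor\frac{c_1\Delta}{\delta\varepsilon}\Big\rfloor\Big\},$$
with $c_1$ small. The hypotheses of Theorem 3 ensure that $k$ is large, $M\ge1$ and $n\ge k^{7/2}$. By (9), $f$ is $L$-Lipschitz and has initial gap at most $\Delta$. Its $(\delta,\varepsilon)$-stationary points correspond exactly to the $(\delta_0,\kappa/5)$-stationary points of $F$. This proves Theorem 3. ∎

## References

1. M. Rando, C. Molinari, S. Villa, L. Rosasco. An optimal structured zeroth-order algorithm for non-smooth optimization. arXiv:2305.16024.
2. O. Shamir. An optimal algorithm for bandit and zero-order convex optimization with two-point feedback. *JMLR*, 2017.
3. V. Yu. Protasov. Algorithms for approximate calculation of the minimum of a convex function from its values. *Math. Notes*, 1996.
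4. Y. T. Lee, A. Sidford, S. Vempala. Efficient convex optimization with membership oracles. *COLT*, 2018.
5. P. Kerger. Closing the oracle-complexity gap in derivative-free convex optimization. arXiv:2607.13335.
6. H. Zhang, C. Zhang, Z. Qi, Z. Lin. Near-optimal lower bounds for randomized algorithms in exact value zeroth-order convex optimization. arXiv:2607.16558.
7. Y. Dorn et al. Lower bounds for gradient-free convex optimization and convex-concave saddle-point problems. arXiv:2610.00345.
8. A. Nemirovski, D. Yudin. *Problem Complexity and Method Efficiency in Optimization*. Wiley, 1983.
9. G. Braun, C. Guzmán, S. Pokutta. Lower bounds on the oracle complexity of nonsmooth convex optimization via information theory. *IEEE Trans. Inf. Theory*, 2017.
10. G. Kornowski, O. Shamir. An algorithm with optimal dimension-dependence for zero-order nonsmooth nonconvex stochastic optimization. *JMLR*, 2024.
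11. Y. Xia, X.-T. Yuan. On global joint lower bounds in zeroth-order nonconvex optimization. arXiv:2610.19652.
12. G. Kornowski. The complexity of finding stationary points in nonsmooth nonconvex optimization. arXiv:2609.17780.
13. A. Carbery, J. Wright. Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$. *Math. Res. Lett.*, 2001.
14. J. R. Dorronsoro. A characterization of potential spaces. *Proc. AMS*, 1985.
15. A. Cutkosky, F. Orabona. Black-box reductions for parameter-free online learning in Banach spaces. *COLT*, 2018.
16. D. Davis, D. Drusvyatskiy, Y. T. Lee, S. Padmanabhan, G. Ye. A gradient sampling method with complexity guarantees for Lipschitz functions in high and low dimensions. arXiv:2112.06969.
17. Y. Carmon, J. Duchi, O. Hinder, A. Sidford. Lower bounds for finding stationary points I. *Math. Program.*, 2020.
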